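\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\diag}{\operatorname{diag}}

\title[Finite presentability of solvable linear groups]
{Triangles of nilpotent groups and finite presentability of solvable linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite presentability of solvable linear groups by means of triangles of nilpotent groups, and prove two theorems. The first says that no algorithm decides whether finitely many invertible upper triangular matrices over $\F_p(s_1,\dots,s_5)$, $p$ odd, generate a finitely presented group. The second exhibits a torsion-free solvable subgroup of $\GL_8(\C)$ which is of type $FP_2$ but is not finitely presented. In both theorems the groups are semi-direct products of a nilpotent group of class two with a free abelian group.
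\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{The problem and our answers}
Bieri and Strebel \cite{BS2} determined which finitely generated metabelian groups are finitely presented. Their criterion is a condition on valuations, called \emph{tameness}, and it shows that a metabelian group is finitely presented if and only if it is of type $FP_2$. Recall that a group $G$ is \emph{of type $FP_2$} if the trivial $\Z G$-module $\Z$ has a projective resolution which is finitely generated in degrees $\le 2$.

It has remained a problem to extend this result to nilpotent-by-abelian groups, and in particular to solvable linear groups, which are virtually nilpotent-by-abelian. We refer to \cite{Str} for a survey, and to \cite{MM}, where the absence of a classification is recorded. Abels \cite{Ab} solved the problem for $S$-arithmetic groups over number fields, in terms of the weights on the first two homology groups of a nilpotent Lie algebra. Sufficient conditions, which strengthen tameness, are known for general nilpotent-by-abelian groups; see \cite[Section 5]{KMN}.

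We show that for solvable linear groups there is no effective criterion, and that type $FP_2$ does not suffice. These are Theorems \ref{thm:undecidable} and \ref{thm:FP2}. Both phenomena occur at the first step beyond metabelian groups, namely for groups $N\rtimes\Z^r$ with $N$ nilpotent of class two.

\subsection{Linear groups attached to triangles}
These are constructed in Section \ref{sec:construction}. Three abelian groups with pairings between them form what we call a \emph{triangle} $\E$. The pairings define three Heisenberg groups, whose amalgam is denoted by $T(\E)$; let $J(\E)$ be the third term of its lower central series. If $\E$ is defined over a suitable ring, we attach to it a finitely generated group $G(\E)$ of upper triangular matrices. Theorem \ref{thm:criterion} states that $G(\E)$ is finitely presented precisely when $J(\E)$ is trivial, and is of type $FP_2$ precisely when $J(\E)$ is perfect. Thus the finiteness properties of the solvable group $G(\E)$ are governed by the group $T(\E)$, which need not be solvable.

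\subsection{Undecidability}
This is the subject of Section \ref{sec:undecidable}. From a projective variety $V$ over $\F_p(s)$, $p$ odd, we compute a triangle $\E$ such that $G(\E)$ is finitely presented if and only if $V$ has a rational point. The first main theorem, Theorem \ref{thm:undecidable}, then follows from Pheidas' theorem \cite{Ph} on Hilbert's tenth problem. For linear groups in general, undecidability is classical, by fibre products in a product of two free groups \cite{Gr}. That method does not produce solvable groups.

\subsection{Type $FP_2$}
The second main theorem, Theorem \ref{thm:FP2}, is proved in Section \ref{sec:FP2}. Its group $N\rtimes \Z^5\subset\GL_8(\C)$ is written down explicitly, using fifth and ninth roots of unity and three transcendental numbers. The first groups of type $FP_2$ that are not finitely presented were found by Bestvina and Brady \cite{BB}; they contain non-abelian free subgroups. Our example also shows that the group-theoretic form of Abels' criterion fails for general solvable linear groups; see Corollary \ref{cor:consequences}.

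\subsection{Tools}
Sections \ref{sec:prelim} and \ref{sec:Baumslag} prepare two known tools: the theorem of Gersten and Stallings \cite{St} on non-positively curved triangles of groups, and the propagation of commutator relations discovered by Baumslag \cite{Ba}. The use of amalgams of nilpotent subgroups for finite presentability goes back to \cite{Ab,AH}. Triangles of nilpotent groups were studied for other purposes in \cite{EJ,CCKW}. As in \cite{BB}, our groups arise as kernels of homomorphisms onto $\Z$.

\section{Preliminaries}\label{sec:prelim}

An unadorned $\otimes$ is taken over $\Z$. We write ${}^ab=aba^{-1}$, $[a,b]=aba^{-1}b^{-1}$, $\Gamma'=[\Gamma,\Gamma]$ and $\gamma_3\Gamma=[\Gamma',\Gamma]$. Recall that $\gamma_3\Gamma$ is the normal closure of the elements $[[a,b],c]$, where $a,b,c$ run over any generating set of $\Gamma$.

\subsection{Finiteness properties of quotients}
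The following is standard.

\begin{lemma}\label{lem:quotient}
Let $P$ be a finitely presented group, $K$ a normal subgroup, and $G=P/K$.
\begin{itemize}
\item[(1)] $G$ is finitely presented if and only if $K$ is the normal closure of a finite set.
\item[(2)] $G$ is of type $FP_2$ if and only if $K/K'$ is a finitely generated $\Z G$-module.
\end{itemize}
\end{lemma}

\begin{proof}
We recall the proof of (2). Write $P=F/L_0$ and $G=F/L$ with $F$ free of finite rank and $L_0\subset L$. By \cite[Lemma 2.1]{BS1}, $G$ is of type $FP_2$ if and only if the $\Z G$-module $L/L'$ is finitely generated. The image of $L_0$ in $L/L'$ is a finitely generated submodule, and the quotient by it is $K/K'$.
\end{proof}

\subsection{Pairings and Heisenberg groups}
By a \emph{pairing} we mean a bi-additive map $\beta:X\times Y\to W$ of abelian groups whose values generate $W$. We let $\Ker\beta$ denote the kernel of $X\otimes Y\to W$. A bi-additive map is \emph{non-singular} if it does not vanish at any pair $(x,y)$ with $x\ne0$ and $y\ne0$.

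The \emph{Heisenberg group} $H(\beta)$ is the set $X\times Y\times W$ with the product
\[
(x,y,w)(x',y',w')=(x+x',\ y+y',\ w+w'+\beta(x,y')).
\]
It is generated by its subgroups $X$ and $Y$, the subgroup $W$ is central, and $[x,y]=\beta(x,y)$. For $x_a\in X$ and $y_a\in Y$ we have
\begin{equation}\label{eq:word}
x_1y_1\cdots x_ny_n=\Big(\sum_a x_a,\ \sum_a y_a,\ \sum_{a\le b}\beta(x_a,y_b)\Big).
\end{equation}
Let $\ell(\beta)$ be the least $n\ge1$ for which such a product, with all $x_a$ and $y_a$ non-zero, is trivial; set $\ell(\beta)=\infty$ if there is none. Always $\ell(\beta)\ge2$. A trivial product with $n=2$ is the commutator $[x_1,y_1]$, whence
\begin{equation}\label{eq:nonsingular}
\ell(\beta)\ge3\quad\text{if $\beta$ is non-singular}.
\end{equation}

\subsection{Triangles}
In what follows a double index $ij$ runs over $12$, $23$, $31$.

\begin{definition}
A \emph{triangle} $\E$ consists of non-zero abelian groups $E_1,E_2,E_3$ and pairings $\beta_{ij}:E_i\times E_j\to W_{ij}$. We let $T(\E)$ be the group obtained from the free product of the three groups $H(\beta_{ij})$ by identifying the two copies of each $E_i$, and we set
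\[ J(\E)=\gamma_3T(\E). \]
\end{definition}

A \emph{morphism} of triangles consists of additive maps on the $E_i$ and the $W_{ij}$ which are compatible with the pairings. It induces a homomorphism between the groups $T$. If it is surjective on each $E_i$, then it induces surjections between the groups $T$ and between the groups $J$.

Let $N(\E)$ be the set $\bigoplus_i E_i\times\bigoplus_{ij}W_{ij}$ with the product
\[
(x,w)(x',w')=\big(x+x',\ w+w'+(\beta_{ij}(x_i,x'_j))_{ij}\big).
\]
This is a nilpotent group of class $\le2$ which contains each $H(\beta_{ij})$.

\begin{lemma}\label{lem:N}
The natural map $T(\E)/J(\E)\to N(\E)$ is an isomorphism.
\end{lemma}

\begin{proof}
In $T(\E)/J(\E)$ the images of the $W_{ij}$ are central. Hence every element can be written as $x_1x_2x_3w_{12}w_{23}w_{31}$ with $x_i\in E_i$ and $w_{ij}\in W_{ij}$. In $N(\E)$ every element has exactly one such expression.
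\end{proof}

\begin{prop}\label{prop:curvature}
Suppose that $\ell(\beta_{ij})\ge n_{ij}$, where the $n_{ij}$ are positive integers with $\sum_{ij}1/n_{ij}=1$, and that $W_{12}\ne0$. Then $J(\E)\ne1$.
\end{prop}

\begin{proof}
The angle of Gersten and Stallings between $E_i$ and $E_j$ in $H(\beta_{ij})$ is $\pi/\ell(\beta_{ij})$. Their theorem (see \cite{St} or \cite[Chapter II.12]{BH}) therefore gives the following. The group $T(\E)$ acts isometrically on a $\mathrm{CAT}(0)$ complex made of copies of a Euclidean triangle with angles $\pi/n_{ij}$. The $2$-cells, edges and vertices correspond to the left cosets of $1$, of the $E_i$ and of the $H(\beta_{ij})$, respectively, and the stabilizer of a point of an open cell is the stabilizer of the corresponding coset.

Assume $J(\E)=1$, so that $T(\E)=N(\E)$. Choose non-zero elements $w\in W_{12}$ and $z\in E_3$. Since $w$ is central, it lies in no conjugate of any $E_i$, and so its fixed points are all vertices. It fixes the two distinct vertices $H(\beta_{12})$ and $zH(\beta_{12})$. It must then fix the unique geodesic between them, a contradiction.
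\end{proof}

\section{Baumslag's ring}\label{sec:Baumslag}

\subsection{Propagation of relations}
Set
\[ R=\Z[t,\,t^{-1},\,(1+t)^{-1}],\qquad U=\langle t,\ 1+t\rangle\subset R^\times. \]
The group $U$ is free abelian of rank $2$. For $e\ge1$, the ring $R^{\otimes e}$ is Noetherian; let $t_1,\dots,t_e$ denote its variables. It is the quotient of the group ring $\Z[U^e]$ by the $e$ relations which equate the group element $1+t_j$ with the sum of $1$ and $t_j$. Let
\[ \Sigma=\{1,t_1\}\times\dots\times\{1,t_e\}\subset U^e. \]

\begin{lemma}\label{lem:propagation}
Let $\Sigma\subset S\subset U^e$. Suppose that whenever $S$ contains two members of a triple
\[
\{u,\ ut_j,\ u(1+t_j)\}\quad\text{or}\quad\{u,\ ut_j^{-1},\ u(1+t_j)^{-1}\},
\]
it contains the third. Then $S=U^e$.
\end{lemma}

\begin{proof}
For $e=1$ these triples are the triangles of the standard triangulation of the plane with vertex set $U\simeq\Z^2$. The set $S$ contains an edge, and any two triangles are joined by a chain of triangles with common edges. In general, apply this to one coordinate after another.
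\end{proof}

The next lemma is essentially Baumslag's \cite{Ba}.

\begin{lemma}\label{lem:metabelian}
If $X$ is a finitely generated $R^{\otimes e}$-module, then $X\rtimes U^e$ is finitely presented.
\end{lemma}

\begin{proof}
Adjoin to $U^e$ a finite set of symbols, one for each module generator of $X$. For all such symbols $a,b$ impose the relations
\[
{}^{(1+t_j)}a=a\cdot{}^{t_j}a\quad(1\le j\le e),\qquad [a,{}^ub]=1\quad(u\in\Sigma).
\]
Fix $a,b$, and let $S$ be the set of $u\in U^e$ with $[a,{}^ub]=1$. Each of ${}^ub$, ${}^{ut_j}b$, ${}^{u(1+t_j)}b$ lies in the subgroup generated by the other two. Hence $S$ satisfies the condition of Lemma \ref{lem:propagation} for triples of the first kind. Since $u\in S$ is equivalent to $[{}^{u^{-1}}a,b]=1$, it does so for those of the second kind. Thus $S=U^e$, and the normal closure of the symbols is abelian. It is then a finitely generated $R^{\otimes e}$-module which maps onto $X$. Finitely many further relations kill the kernel.
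\end{proof}

\subsection{Finite presentations for Heisenberg groups}

\begin{prop}\label{prop:Heisenberg}
Let $X$ and $Y$ be finitely generated $R^{\otimes e}$-modules. Let $U^e\times U^e$ act on $X$ through the first factor and on $Y$ through the second. If $\beta:X\times Y\to W$ is a pairing such that $\Ker\beta$ is stable under this group, then $H(\beta)\rtimes(U^e\times U^e)$ is finitely presented.
\end{prop}

\begin{proof}
The group $(X*Y)\rtimes(U^e\times U^e)$ is the amalgam of $X\rtimes(U^e\times U^e)$ and $Y\rtimes(U^e\times U^e)$ over $U^e\times U^e$. By Lemma \ref{lem:metabelian} it is finitely presented. Choose finite sets $X_0\subset X$ and $Y_0\subset Y$ of module generators, and impose the finitely many relations
\[
[ua',\,{}^ba]=1,\quad [ub',\,{}^ab]=1\qquad(a,a'\in X_0,\ b,b'\in Y_0,\ u\in\Sigma).
\]

Fix $a,a',b$. The first factor $U^e$ centralizes $b$, so for any $u\in U^e$ the relation $[ua',{}^ba]=1$ is equivalent to $[a',{}^b(u^{-1}a)]=1$. As in the last proof, Lemma \ref{lem:propagation} shows that it holds for all $u$. The set $U^eX_0$ generates $X$ as a group. Conjugating by $U^e\times U^e$ we therefore obtain $[X,{}^yX]=1$ for all $y\in U^eY_0$. By symmetry, $[Y,{}^xY]=1$ for all $x\in U^eX_0$. For such $x$ and $y$ the element
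\[ [x,y]=x\cdot{}^y(x^{-1})={}^xy\cdot y^{-1} \]
commutes with $X$ and with $Y$. Hence $X$ and $Y$ now generate a group of class $\le2$, and the commutator defines an equivariant homomorphism from $X\otimes Y$ to its center.

Now $\Ker\beta$ is a submodule of the Noetherian $R^{\otimes2e}$-module $X\otimes Y$. So finitely many further relations kill its image. After this, every element of $\langle X,Y\rangle$ has the form $xyw$ with $w$ in the image of $W$. It follows that the natural surjection of $\langle X,Y\rangle$ onto $H(\beta)$ is injective.
\end{proof}

\section{The linear group of a triangle}\label{sec:construction}

\subsection{Construction}
Let $\Bbbk$ be $\Z$ or $\F_p$, let $d\ge0$, and set $\Lambda=\Bbbk\otimes R^{\otimes d}$. We say that a triangle $\E$ is \emph{defined over $\Lambda$} if the $E_i$ and $W_{ij}$ are free $\Lambda$-modules of finite rank and the $\beta_{ij}$ are $\Lambda$-bilinear. Throughout this section $\E$ is such a triangle.

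Let $\widetilde\E$ be the triangle given by
\begin{gather*}
\widetilde E_i=E_i\otimes R,\qquad \widetilde W_{ij}=W_{ij}\otimes R\otimes R,\\
\widetilde\beta_{ij}(x\otimes r,\ y\otimes r')=\beta_{ij}(x,y)\otimes r\otimes r'.
\end{gather*}
Each $\widetilde E_i$ is a finitely generated $R^{\otimes(d+1)}$-module, on which the first $d$ factors act through $\Lambda$. The group $(U^{d+1})^3$ acts on $\widetilde\E$: the element $(u_1,u_2,u_3)$ acts on $\widetilde E_i$ by $u_i$, and on $\widetilde W_{ij}$ in the induced way. Let $\ord:U^{d+1}\to\Z$ be the exponent of $t$ in the last factor, and set
\[
Q=\{(u_1,u_2,u_3)\in(U^{d+1})^3\mid \ord u_1+\ord u_2+\ord u_3=0\}.
\]
This is a free abelian group of rank $6d+5$. It projects onto the product of any two of the three factors.

\begin{definition}
We set $G(\E)=N(\widetilde\E)\rtimes Q$.
\end{definition}

This group is generated by a basis of $Q$ together with the elements $x\otimes1$, where $x$ runs over $\Lambda$-bases of the $E_i$.

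\begin{prop}\label{prop:linear}
$G(\E)$ is isomorphic to a group of upper triangular matrices over the fraction field $\mathbb{L}$ of $\Lambda\otimes R^{\otimes3}$. The matrices of the generators can be computed from $\E$.
\end{prop}

\begin{proof}
Using the $i$-th of the three added copies of $R$ for the index $i$, we have embeddings
\[
\widetilde E_i\subset E_i\otimes_\Lambda\mathbb{L},\qquad
\widetilde W_{ij}\subset W_{ij}\otimes_\Lambda\mathbb{L},\qquad
Q\subset(\mathbb{L}^\times)^3.
\]
Let $(x,w)\in N(\widetilde\E)$ and $(u_1,u_2,u_3)\in Q$ act on $(W_{ij}\oplus E_j\oplus\Lambda)\otimes_\Lambda\mathbb{L}$ by the block matrices
\[
\begin{pmatrix}1&\beta_{ij}(x_i,-)&w_{ij}\\0&1&x_j\\0&0&1\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}u_iu_j&0&0\\0&u_j&0\\0&0&1\end{pmatrix}.
\]
This is a representation of $G(\E)$, from which one reads off $x_j$, $w_{ij}$ and $u_j$. The direct sum over the three pairs $ij$ is therefore faithful.
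\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:criterion}
Let $\E$ be a triangle defined over $\Lambda$.
\begin{itemize}
\item[(1)] $G(\E)$ is finitely presented if and only if $J(\E)=1$.
\item[(2)] $G(\E)$ is of type $FP_2$ if and only if $J(\E)$ is perfect.
\end{itemize}
\end{theorem}

Set $P=T(\widetilde\E)\rtimes Q$ and $K=J(\widetilde\E)$. By Lemma \ref{lem:N} we have $G(\E)=P/K$.

\begin{lemma}\label{lem:P}
$P$ is finitely presented.
\end{lemma}

\begin{proof}
The group $H(\widetilde\beta_{ij})\rtimes Q$ maps onto $H(\widetilde\beta_{ij})\rtimes(U^{d+1}\times U^{d+1})$ with finitely generated abelian kernel. So it is finitely presented by Proposition \ref{prop:Heisenberg}. The group $P$ is obtained from the free product of these three groups by identifying the two copies of each $\widetilde E_i\rtimes Q$, and the latter groups are finitely generated.
\end{proof}

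Any two of the $\widetilde E_i$ generate a subgroup of class $\le2$. Hence $K$ is the normal closure in $T(\widetilde\E)$ of the set $\mathcal{C}$ of all elements
\begin{equation}\label{eq:triple}
[[x_i\otimes r_i,\ x_j\otimes r_j],\ x_k\otimes r_k],\qquad\{i,j,k\}=\{1,2,3\},
\end{equation}
where $x_i\in E_i$ and $r_i\in R$ for $i=1,2,3$.

\begin{lemma}\label{lem:Phi}
Let $K_0$ be the normal closure in $P$ of a finite subset $\mathcal{C}_0\subset\mathcal{C}$. There is a surjective homomorphism $\Phi:T(\widetilde\E)\to T(\E)$ such that $\Phi(K_0)=1$ and $\Phi(K)=J(\E)$.
\end{lemma}

\begin{proof}
Regard $R$ as a subring of $\Z((t))$, and note that $1+t$ is a unit in $\Z[[t]]$. Write each element of $\mathcal{C}_0$ in the form \eqref{eq:triple}, and choose $c$ so that all the $r_i$ which occur lie in $t^{1-c}\Z[[t]]$. Let $\varphi:R\to\Z$ be the coefficient of $t^{-c}$. The maps $\mathrm{id}\otimes\varphi$ and $\mathrm{id}\otimes\varphi\otimes\varphi$ form a surjective morphism $\widetilde\E\to\E$. Let $\Phi$ be the induced homomorphism; then $\Phi(K)=J(\E)$.

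The group $K_0$ is the normal closure in $T(\widetilde\E)$ of the $Q$-translates of $\mathcal{C}_0$. Every $(u_1,u_2,u_3)\in Q$ has a component with $\ord u_i\ge0$. For this index, $u_i(x_i\otimes r_i)$ has the form $x'\otimes r'$ with $r'\in t^{1-c}\Z[[t]]$, and so it is killed by $\Phi$. Since each commutator \eqref{eq:triple} has an entry of every index, $\Phi$ kills all the translates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By Lemma \ref{lem:P} we may apply Lemma \ref{lem:quotient}. If $G(\E)$ is finitely presented, then $K=K_0$ for some finite $\mathcal{C}_0$, and Lemma \ref{lem:Phi} gives $J(\E)=1$. If $G(\E)$ is of type $FP_2$, then $K=K_0K'$ for some finite $\mathcal{C}_0$, and the same lemma gives $J(\E)=J(\E)'$.

For the converses let $r=(r_1,r_2,r_3)\in R^3$. The maps $x\mapsto x\otimes r_i$ on $E_i$ and $w\mapsto w\otimes r_i\otimes r_j$ on $W_{ij}$ form a morphism $\E\to\widetilde\E$. Let $\Psi_r$ be the induced homomorphism. The subgroups $\Psi_r(J(\E))$ lie in $K$, and their union contains $\mathcal{C}$. Thus $K$ is generated by homomorphic images of $J(\E)$. It is trivial if $J(\E)$ is trivial, and perfect if $J(\E)$ is perfect.
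\end{proof}

\section{Undecidability of finite presentability}\label{sec:undecidable}

In this section $p$ is an odd prime, and $L=\F_p(s)$.

\subsection{The first main theorem}

\begin{theorem}\label{thm:undecidable}
There is no algorithm which, given $n$ and a finite set of upper triangular matrices in $\GL_n(\F_p(s_1,\dots,s_5))$, decides whether they generate a finitely presented group. This remains true if the group is known to have the form $N\rtimes\Z^{17}$ with $N$ nilpotent of class two.
\end{theorem}

\subsection{Rational points on projective varieties}
Pheidas \cite{Ph} proved that no algorithm decides whether a system of polynomial equations over $\F_p[s]$ has a solution in $L$. We need the projective version. Reductions of this kind are known (see \cite{Po}); we include a short one.

\begin{lemma}\label{lem:projective}
No algorithm decides whether a finite system of homogeneous quadratic equations over $L$ has a non-zero solution in $L$.
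\end{lemma}

\begin{proof}
Fix a non-square $\varepsilon\in\F_p$, and let $h$ be $h_1=s$ or $h_2=(s-1)/(s+1)$. Let $Y_h\subset\mathbb{P}^4$ be the quadric
\[
y_0^2-\varepsilon y_1^2-hy_2^2+\varepsilon h\big(z_1^2+(h+h^{-1})z_0^2\big)=0.
\]
The diagonal form $\langle1,-\varepsilon,-h,\varepsilon h\rangle$ is anisotropic at the zero of $h$. Hence $z_0\ne0$ at every $L$-point of $Y_h$.

We claim that every $x\in L$ which is regular at the zero and at the pole of $h$ is a value of $z_1/z_0$ on $Y_h(L)$. Set $c=\varepsilon h(x^2+h+h^{-1})$. At these two places $c$ has even valuation, so $\langle1,-\varepsilon,c\rangle$ is isotropic there. At every other place $\langle1,-\varepsilon,-h\rangle$ has unit coefficients, and so is isotropic. By the Hasse--Minkowski theorem, $\langle1,-\varepsilon,-h,c\rangle$ has a non-trivial zero over $L$. Its last coordinate is non-zero, since $\langle1,-\varepsilon,-h\rangle$ is anisotropic. This proves the claim.

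By weak approximation every element of $L$ is a sum $x'+x''$ with $x'$ regular at $0,\infty$ and $x''$ regular at $\pm1$. Given polynomial equations in $r$ unknowns, substitute for each unknown the sum of the two functions $z_1/z_0$ on its own copy of $Y_{h_1}\times Y_{h_2}$, and clear denominators. We obtain a closed subscheme of $(Y_{h_1}\times Y_{h_2})^r$ which has an $L$-point if and only if the given equations have a solution in $L$. The Segre and Veronese embeddings present it, effectively, as an intersection of quadrics in a projective space. Now apply Pheidas' theorem.
\end{proof}

\subsection{The triangle of a variety}
Let $V\subset\mathbb{P}^{n-1}_L$ be given by quadratic forms. Set
\[
O=\F_p[s,s^{-1},(1+s)^{-1}],\qquad A=O^n,\qquad C=A\otimes_OA\simeq O^{n^2}.
\]
Take the symmetric bilinear forms associated with the quadratic forms, together with the forms $x_ay_b-x_by_a$. Their $L$-span has dimension $\le n^2$. Choose a basis of it with coefficients in $O$, and pad it with zeros, to obtain an $O$-bilinear map $b:A\times A\to C$. For non-zero $x,y$ we have $b(x,y)=0$ if and only if $x$ and $y$ represent one and the same point of $V$. Since $O$ is a principal ideal domain, we have the following alternative.
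\begin{itemize}
\item[(a)] If $V(L)=\emptyset$, then $b$ is non-singular.
\item[(b)] If $V(L)\ne\emptyset$, then $b(v,v)=0$ for some unimodular $v\in A$.
\end{itemize}

Let $\mathcal{G}=\GL_n(\F_p)$, and let $\mathcal{K}=\{*\}\sqcup(\mathcal{G}\times\mathcal{G})$; we call the elements of $\mathcal{K}$ \emph{colors}. To each color we attach a bilinear map $A\times A\to C$ by
\[
b_*(x,y)=x\otimes y,\qquad b_{(g,h)}(x,y)=b(g^{-1}x,\ h^{-1}y).
\]

\begin{lemma}\label{lem:coloring}
One can compute an integer $m\ge1$ and three maps $\kappa_{ij}:(\Z/m)^2\to\mathcal{K}$ with the following property. For every cyclic permutation $(i,j,k)$ of $(1,2,3)$, all $l,q\in\Z/m$ and all $c_1,c_2,c_3\in\mathcal{K}$, there is $r\in\Z/m$ such that
\[
\kappa_{ij}(r,q-r)=c_1,\qquad\kappa_{jk}(q-r,l)=c_2,\qquad\kappa_{ki}(l,r)=c_3.
\]
\end{lemma}

\begin{proof}
Choose all values of the three maps independently and uniformly at random. For fixed $(i,j,k)$, $l$, $q$ and colors, the conditions for distinct $r$ involve disjoint sets of values. Hence the property fails with probability at most $3m^2|\mathcal{K}|^3(1-|\mathcal{K}|^{-3})^m$, which is less than $1$ for large $m$. An exhaustive search therefore terminates.
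\end{proof}

Let $\Lambda=O[\pi,\pi^{-1},(1+\pi)^{-1}]$, where $\pi$ is a new variable; thus $\Lambda=\F_p\otimes R^{\otimes2}$. Let $\Lambda_m=\Lambda[\tau]/(\tau^m-\pi)$, and set
\[ E_i=A\otimes_O\Lambda_m,\qquad W_{ij}=C\otimes_O\Lambda_m. \]
These are free $\Lambda$-modules of finite rank. Define $\Lambda$-bilinear maps by
\[
\beta_{ij}(x\tau^r,\ y\tau^l)=b_{\kappa_{ij}(r,l)}(x,y)\,\tau^{r+l}\qquad(x,y\in A,\ r,l\in\Z).
\]
This makes sense because $\kappa_{ij}$ has period $m$ in each argument. By Lemma \ref{lem:coloring} with $c_1=*$, the values of $\beta_{ij}$ generate $W_{ij}$. We have thus computed a triangle $\E_V$ defined over $\Lambda$.

\begin{prop}\label{prop:variety}
$J(\E_V)=1$ if and only if $V(L)\ne\emptyset$.
\end{prop}

\begin{proof}
Suppose $V(L)=\emptyset$. By (a), all the maps $b_c$, $c\in\mathcal{K}$, are non-singular. Let $x\in E_i$ and $y\in E_j$ be non-zero. To see that $\beta_{ij}(x,y)\ne0$, we may multiply $x$ and $y$ by powers of $1+\pi$ and assume that they lie in $A[\tau,\tau^{-1}]$. If $x_r\tau^r$ and $y_l\tau^l$ are their terms of highest degree, then the coefficient of $\tau^{r+l}$ in $\beta_{ij}(x,y)$ is $b_{\kappa_{ij}(r,l)}(x_r,y_l)\ne0$. So each $\beta_{ij}$ is non-singular. By \eqref{eq:nonsingular} and Proposition \ref{prop:curvature}, applied with all $n_{ij}=3$, we have $J(\E_V)\ne1$.

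Suppose $V(L)\ne\emptyset$, and let $v$ be as in (b). Since $\mathcal{G}$ spans the matrix algebra and $v$ is unimodular, the vectors $gv$, $g\in\mathcal{G}$, span $A$ over $O$. Let $(i,j,k)$ be a cyclic permutation, and take
\[
z=\lambda\,(hv)\tau^l\in E_k,\qquad w=\mu\,(gv\otimes g'v)\tau^q\in W_{ij},
\]
where $\lambda,\mu\in\Lambda$, $g,g',h\in\mathcal{G}$ and $l,q\in\Z$. Such elements generate $E_k$ and $W_{ij}$ as groups. Choose $r$ by Lemma \ref{lem:coloring} for the colors $c_1=*$, $c_2=(g',h)$, $c_3=(h,g)$, and set
\[
x=\mu\,(gv)\tau^r\in E_i,\qquad y=(g'v)\tau^{q-r}\in E_j.
\]
Then $\beta_{ij}(x,y)=w$, while $\beta_{jk}(y,z)$ and $\beta_{ki}(z,x)$ are multiples of $b(v,v)=0$. Therefore $z$ commutes in $T(\E_V)$ with $x$ and $y$, and hence with $w=[x,y]$. This shows that every $W_{ij}$ is central in $T(\E_V)$, whence $J(\E_V)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
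Given $V$, we compute $\E_V$, and then by Proposition \ref{prop:linear} a finite set of upper triangular matrices which generate $G(\E_V)$. Here $d=2$, so $Q\simeq\Z^{17}$ and $\mathbb{L}$ is a rational function field in five variables over $\F_p$. By Theorem \ref{thm:criterion} and Proposition \ref{prop:variety}, this group is finitely presented if and only if $V(L)\ne\emptyset$. The latter is undecidable by Lemma \ref{lem:projective}.
\end{proof}

\begin{rem}
The proof uses the arithmetic of $\F_p(s)$ with $p$ odd. We make no claim about the corresponding decision problem in characteristic $0$ or $2$.
\end{rem}

\section{A solvable linear group of type $FP_2$}\label{sec:FP2}

\subsection{The second main theorem}
Let $\zeta$ and $\eta$ be primitive complex roots of unity of orders $5$ and $9$, respectively. Let $\tau$ be a variable, and set
\[ f=(\tau-\zeta)(\tau-\zeta^2),\qquad g=(\tau-\eta)(\tau-\eta^2). \]
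A subscript $\le n$ will indicate the polynomials of degree at most $n$. Let $\E_0$ be the triangle, defined over $\Lambda=\Z$, with
\begin{gather*}
E_1=\Z[\zeta],\qquad E_2=\Z[\tau]_{\le3},\qquad E_3=\Z[\eta],\\
W_{12}=\Z[\zeta][\tau]/(f),\qquad W_{23}=\Z[\eta][\tau]/(g),\qquad W_{31}=0,\\
\beta_{12}(x,y)=xy\bmod f,\qquad\beta_{23}(y,z)=yz\bmod g.
\end{gather*}

\begin{theorem}\label{thm:FP2}
The group $G(\E_0)$ is of type $FP_2$, but is not finitely presented. It has the form $N\rtimes\Z^5$ with $N$ torsion-free nilpotent of class two, and it embeds in the group of upper triangular matrices in $\GL_8(\C)$.
\end{theorem}

\subsection{A condition for perfectness}

\begin{prop}\label{prop:perfect}
Let $\E$ be a triangle in which the $E_i$ are finitely generated abelian groups and $W_{31}=0$. Suppose that
\begin{equation}\label{eq:span}
\text{$\Ker\beta_{12}\otimes E_3$ and $E_1\otimes\Ker\beta_{23}$ together span $E_1\otimes E_2\otimes E_3$.}
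\end{equation}
Then $J(\E)$ is perfect.
\end{prop}

\begin{proof}
Write $T=T(\E)$ and $J=J(\E)$. The letters $x,y,z$ denote elements of $E_1,E_2,E_3$. Since $W_{31}=0$, the subgroups $E_1$ and $E_3$ commute. Set
\[
D_{x,z}={}^{xz}E_2,\qquad A_z={}^z(E_2\times W_{12}),\qquad C_x={}^x(E_2\times W_{23}).
\]
We call these subgroups \emph{cells}, \emph{rows} and \emph{columns}. They are abelian, and $D_{x,z}\subset A_z\cap C_x$. The normal closure $B$ of $E_2$ in $T$ is generated by the cells. It contains the rows and the columns, and so is generated by either of these two families.

\medskip
\noindent\textbf{Step 1. $J=B'$.}
The image of $B$ in $T/J$ is generated by $E_2$ and central elements, whence $B'\subset J$. Write $B/B'$ additively, as a module over $E_1\times E_3$. In it we have $(x-1)y=\beta_{12}(x,y)$ and $(z-1)y=-\beta_{23}(y,z)$. Therefore
\[
(x-1)(z-1)y=(z-1)\beta_{12}(x,y)=-(x-1)\beta_{23}(y,z).
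\]
The last two expressions show that this is additive in each of $x,y,z$, and that it vanishes on both subgroups in \eqref{eq:span}. So it is zero. This means that $W_{12}$ and $W_{23}$ are central in $T/B'$, whence $J\subset B'$. We have also obtained
\begin{equation}\label{eq:affine}
{}^{xz}y=y+\beta_{12}(x,y)-\beta_{23}(y,z)\quad\text{in } B/B'.
\end{equation}

\medskip
\noindent\textbf{Step 2. $B'=[B',B]$.}
The commutator induces a bi-additive map $\omega$ on $B/B'$ whose values generate $B'/[B',B]$. By \eqref{eq:affine}, $B/B'$ is generated by $E_2$, $W_{12}$ and $W_{23}$. Since $A_0$ and $C_0$ are abelian, it remains to show that $\omega(W_{12},W_{23})=0$. Let $w\in W_{12}$. The elements ${}^zw$ and ${}^zy$ of $A_z$ commute, and their classes in $B/B'$ are $w$ and $y-\beta_{23}(y,z)$. Since $\omega(w,y)=0$, we get $\omega(w,\beta_{23}(y,z))=0$, as required.

\medskip
\noindent\textbf{Step 3. An affine action.}
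Assume $J\ne J'$. Since $T$ is finitely generated, $J/J'$ is a finitely generated module over the finitely generated nilpotent group $T/J$. It has a simple quotient. By a theorem of P.~Hall \cite{Ha}, every simple module over a finitely generated nilpotent group is finite. Regarded as a module over the abelian group $B/B'$, this finite quotient has in turn a simple quotient. The latter is a finite field $F$ on which $B/B'$ acts through a character $\chi:B/B'\to F^\times$.

Thus $B$ has a quotient which is an extension of $B/B'$ with kernel $F$. By Step 2 we have $\chi\ne1$. A central element of $B/B'$ then acts on $F$ by a scalar different from $1$, so $H^2(B/B',F)=0$ and the extension splits. Consequently $B$ acts on the affine line $F$, with linear part $\chi$, and without a fixed point.

\medskip
\noindent\textbf{Step 4. A contradiction.}
Call a cell \emph{active} if $\chi$ is non-trivial on it. An active cell has a unique fixed point on the line. The row and the column containing it are abelian, and so they have that point as their unique fixed point.

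Define elements of the group $\mathrm{Hom}(E_2,F^\times)$ by
\[
\lambda=\chi|_{E_2},\qquad a_x(y)=\chi(\beta_{12}(x,y)),\qquad c_z(y)=\chi(\beta_{23}(y,z)).
\]
The maps $x\mapsto a_x$ and $z\mapsto c_z$ are homomorphisms. By \eqref{eq:affine}, $D_{x,z}$ is active if and only if $\lambda a_x\ne c_z$. Let $S_1=\{\lambda a_x\mid x\in E_1\}$ and $S_2=\{c_z\mid z\in E_3\}$.

If $S_1\not\subset S_2$, then for some $x$ all cells $D_{x,z}$ are active. The fixed point of $C_x$ is then fixed by every row, and hence by $B$, which is impossible. Similarly $S_2\subset S_1$. So $S_1=S_2$, and this group has at least two elements, since some cell is active. If it has at least three, then any two rows have active cells in a common column. All rows then have the same fixed point, which is again impossible.

We are left with $S_1=S_2=\{1,\mu\}$, where $\mu$ has order $2$. There are then non-zero homomorphisms $\xi_i:E_i\to\Z/2$ such that
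\[
\mu(y)=(-1)^{\xi_2(y)},\qquad a_x=\mu^{\xi_1(x)},\qquad c_z=\mu^{\xi_3(z)}.
\]
By the definition of $a_x$ and $c_z$, the form $\xi_1\otimes\xi_2$ vanishes on $\Ker\beta_{12}$, and $\xi_2\otimes\xi_3$ vanishes on $\Ker\beta_{23}$. The non-zero form $\xi_1\otimes\xi_2\otimes\xi_3$ now contradicts \eqref{eq:span}.
\end{proof}

\subsection{Proof of the theorem}

\begin{lemma}\label{lem:E0perfect}
$J(\E_0)$ is perfect.
\end{lemma}

\begin{proof}
We verify \eqref{eq:span}. The ring $\mathcal{O}=\Z[\zeta]\otimes\Z[\eta]$ is the cyclotomic ring $\Z[\zeta\eta]$, and $E_1\otimes E_2\otimes E_3=\mathcal{O}[\tau]_{\le3}$. The two subgroups in \eqref{eq:span} are $f\,\mathcal{O}[\tau]_{\le1}$ and $g\,\mathcal{O}[\tau]_{\le1}$. The determinant of $f,\tau f,g,\tau g$ with respect to the basis $1,\tau,\tau^2,\tau^3$ is, up to sign, the resultant
\[ \prod_{a,b\in\{1,2\}}(\zeta^a-\eta^b). \]
Each $\zeta^{-a}\eta^b$ is a root of unity of order $45$, which is not a prime power. Hence each factor is a unit of $\mathcal{O}$, and \eqref{eq:span} follows.
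\end{proof}

\begin{lemma}\label{lem:E0nontrivial}
$J(\E_0)\ne1$.
\end{lemma}

\begin{proof}
Let $\overline\E_0$ be the reduction of $\E_0$ modulo $2$. Since $J(\E_0)$ maps onto $J(\overline\E_0)$, it suffices to show that the latter is non-trivial. We apply Proposition \ref{prop:curvature} with $(n_{12},n_{23},n_{31})=(4,4,2)$. The calculation is the one familiar from rank-metric codes \cite{De}.

The integer $2$ has order $4$ modulo $5$ and order $6$ modulo $9$. Hence $\overline E_1=\F_{16}$ and $\overline E_3=\F_{64}$, and the maps $y\mapsto y(\zeta)$ and $y\mapsto y(\eta)$ are injective on $\overline E_2=\F_2[\tau]_{\le3}$. In particular $\overline\beta_{12}$ and $\overline\beta_{23}$ are non-singular.

Suppose that $x_1y_1x_2y_2x_3y_3=1$ in $H(\overline\beta_{12})$, with all factors non-zero. By \eqref{eq:word} we have $x_3=x_1+x_2$, $y_3=y_1+y_2$ and
\[ \overline\beta_{12}(x_1,y_1)+\overline\beta_{12}(x_3,y_2)=0. \]
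Set $e_a=y_a(\zeta)$, so that $y_a(\zeta^2)=e_a^2$. Evaluation at $\tau=\zeta$ and at $\tau=\zeta^2$ gives
\[ x_1e_1+x_3e_2=0,\qquad x_1e_1^2+x_3e_2^2=0. \]
The determinant of this system is $e_1e_2(e_1+e_2)=e_1e_2e_3\ne0$. So $x_1=0$, a contradiction. Thus $\ell(\overline\beta_{12})\ge4$.

Likewise, a relation $y_1z_1y_2z_2y_3z_3=1$ in $H(\overline\beta_{23})$ gives $\overline\beta_{23}(y_1,z_1)+\overline\beta_{23}(y_3,z_2)=0$. The same determinant, with $\eta$ in place of $\zeta$, shows that $z_1=0$. Thus $\ell(\overline\beta_{23})\ge4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FP2}]
The first assertion follows from Theorem \ref{thm:criterion} and the last two lemmas. Here $d=0$, so $Q\simeq\Z^5$. The group $N=N(\widetilde\E_0)$ is torsion-free, since the $\widetilde E_i$ and $\widetilde W_{ij}$ are.

Choose algebraically independent numbers $t_1,t_2,t_3\in\C$, and embed the copy of $R$ belonging to the index $i$ in $\C$ by $t\mapsto t_i$. Send the element of $N$ with coordinates $x\in\widetilde E_1$, $y\in\widetilde E_2$, $z\in\widetilde E_3$, $w\in\widetilde W_{12}$, $w'\in\widetilde W_{23}$ to
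\[
\begin{pmatrix}1&x&w(\zeta)&w(\zeta^2)\\0&1&y(\zeta)&y(\zeta^2)\\0&0&1&0\\0&0&0&1\end{pmatrix}
\oplus
\begin{pmatrix}1&0&y(\eta)&w'(\eta)\\0&1&y(\eta^2)&w'(\eta^2)\\0&0&1&z\\0&0&0&1\end{pmatrix},
\]
and send $(u_1,u_2,u_3)\in Q$ to $\diag(u_1u_2,u_2,1,1)\oplus\diag(u_2u_3,u_2u_3,u_3,1)$. This defines a homomorphism on $G(\E_0)$. It is injective, since all coordinates can be recovered from the entries.
\end{proof}

\begin{rem}
Condition \eqref{eq:span} passes to the triangle $\overline\E_0$, which is defined over $\F_2$. Hence $G(\overline\E_0)$ is a solvable linear group over $\F_2(t_1,t_2,t_3)$ which is of type $FP_2$ and is not finitely presented.
\end{rem}

\subsection{Consequences}
The two properties in Part 1 below are the group-theoretic counterparts of the two conditions of Abels \cite{Ab}.

\begin{corollary}\label{cor:consequences}
Let $G=N\rtimes Q$ be the group of Theorem \ref{thm:FP2}.
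\begin{itemize}
\item[(1)] The $\Z Q$-module $N/N'$ is tame, and the $\Z Q$-module $H_2(N,\Z)$ is finitely generated. Thus these two conditions do not imply finite presentability for solvable linear groups.
\item[(2)] $G$ is not a quotient of any finitely presented solvable group.
\end{itemize}
\end{corollary}

\begin{proof}
(1) Tameness is a necessary condition for a solvable group to be of type $FP_2$, by \cite{BS2}. Since $G$ is of type $FP_2$, the module $H_2(N,\Z)=H_2(G,\Z Q)$ is a subquotient of a finitely generated module over the Noetherian ring $\Z Q$.

(2) The group $G$ is the direct limit of the finitely generated groups $P/K_0$, where $K_0$ is as in Lemma \ref{lem:Phi}. A surjection onto $G$ from a finitely presented group therefore lifts to a surjection onto some $P/K_0$. By that lemma, a subgroup of $P/K_0$ maps onto the non-trivial perfect group $J(\E_0)$. So $P/K_0$ is not solvable.
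\end{proof}

\end{document}
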